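\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}

\title[Simple $p$-groups acting freely]{Simple $p$-groups of
fixed-point-free automorphisms:\\ on Sozutov's problem from the
Kourovka Notebook}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A nontrivial finite group of fixed-point-free automorphisms of an
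abelian group has nontrivial centre. In Problem 10.60 of the Kourovka
Notebook, Sozutov asked whether this remains true for periodic groups.
We show that it does not: for every prime $p\ge5$, an infinite simple
$p$-group acts freely on a torsion-free abelian group. Consequently,
Burnside's theorem that a $p$-group acting freely has a unique
subgroup of order $p$ extends to infinite groups exactly when $p\le3$.
We also obtain an infinite $5$-group, generated by two elements of
order five, in which every nonidentity element is fixed-point-free.
The proof rests on a Gauss--Bonnet inequality for systems of vector
spaces over negatively curved $2$-complexes. This inequality yields an
unobstructed module in characteristic $p$, which we lift to
characteristic zero.
\end{abstract}
\maketitle

\section{Statements, conventions, and earlier work}
A group $G$ acts \emph{freely} on an abelian group $A\ne0$ if
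$ag\ne a$ whenever $a\ne0$ and $g\ne1$. Equivalently, $G$ is a group
of \emph{regular} automorphisms of $A$. The finite groups with such an
action are the Frobenius complements, whose structure was determined
by Zassenhaus \cite{Zassenhaus}. His starting point is Burnside's
theorem that their Sylow subgroups are cyclic or generalized
quaternion. It follows from this theory that a nontrivial finite
Frobenius complement has nontrivial centre.

Several problems in the Kourovka Notebook \cite{Notebook} ask how much
of this survives for periodic groups. Problem 10.60, posed by Sozutov
in 1986, asks whether the centre is still nontrivial. An involution
must act as $-1$, and Zhurtov \cite{Zhurtov} proved that the elements
of order three generate a finite subgroup. So the answer is positive
when there is an element of order two or three. For $\{2,3\}$-groups
see \cite{Lytkina,ZLMS}, and for groups of exponent five see
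\cite{Jabara}. Periodic groups acting freely need not be locally
finite \cite{Sozutov}. Such examples come from Adian's central
extensions of Burnside groups \cite{Adian}, and their elements of
prime order are central.

Problem 18.63 asks for an analogue of Zhurtov's theorem for two
automorphisms of order five. Nnuga Mongo \cite{Mongo} answered it
negatively by a Golod--Shafarevich argument. In that example the two
generators are fixed-point-free, but the action is not free, since the
group has elements of order $11$ and the module has characteristic
$11$. We prove the following.

\begin{theorem}[10.60]\label{thm:simple}
For every prime $p\ge5$ there is an infinite simple $p$-group $G$ that
acts freely on a nonzero torsion-free abelian group. Moreover, for any
nonidentity $c,h\in G$, the element $h$ is a product of three
conjugates of $c$.
\end{theorem}

\begin{theorem}[18.63 for free actions]\label{thm:two}
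For every prime $p\ge5$ there is an infinite $p$-group with trivial
centre, generated by two elements of order $p$, that acts freely on a
nonzero torsion-free abelian group.
\end{theorem}

\begin{theorem}[The range of Burnside's theorem]\label{thm:range}
For a prime $p$ the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every nontrivial $p$-group acting freely on an abelian group has
exactly one subgroup of order $p$.
\item Every such group has nontrivial centre.
\item $p\le3$.
\end{enumerate}
\end{theorem}

We obtain no bound on the exponent, so Mazurov's Problem 14.58(a) on
groups of prime exponent is not settled here.

The plan is as follows. We want every element $g$ of order $p$ to
satisfy $1+g+\dots+g^{p-1}=0$. Modulo $p$ these equations always have
a solution, namely the trivial module. The difficulty is to find a
solution that lifts to characteristic zero. Section~\ref{sec:links}
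introduces a linear condition on the links of a $2$-complex and shows
that it survives the attachment of arcs. Section~\ref{sec:modules}
derives a liftable module from this condition.
Section~\ref{sec:groups} builds the complexes.

The link condition is a linear version of Wise's sectional curvature
\cite{Wise}. We combine it with Stallings folds \cite{Stallings}, in a
setting close to Friedman's sheaves on graphs \cite{Friedman}.
Deforming the relations at cone points by means of a vanishing
obstruction is an idea from the theory of orbifold Hecke algebras
\cite{ER}.

Until the proof of Theorem~\ref{thm:range}, we fix a prime $p\ge5$ and
put $K=\F_p$. Modules are right modules, and dimensions are taken
over $K$.

\section{A linear link condition}\label{sec:links}
\subsection{Systems of subspaces}
For a cyclic $p$-group $C=\langle w\rangle$ of order $pn$, put
$d=(p-1)n$ and
\[
 \widetilde W=\Z_p[C]/(1+w^n+\dots+w^{(p-1)n}),\qquad
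 W=\widetilde W/p\widetilde W=K[w]/(w-1)^d .
\]
Here $\Z_p$ is the ring of $p$-adic integers. For $C=1$ put
$\widetilde W=\Z_p$, $W=K$ and $d=1$. For a finite-dimensional
$W$-module $M$ write $|M|=\dim M/d$, and let $M_C$ be the space of
coinvariants. We use three facts.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item $|M|\le\dim M_C$, with equality exactly when $M$ is free.
\item If $|vW|>1/4$ and $1\ne g\in C$, then $v$ and $vg$ are linearly
independent.
\item If $vW\cong W$, then the translates of $v$ by at most four
distinct elements of $C$ are linearly independent.
\end{enumerate}
The first follows from the Jordan form. In (W2), dependence forces
$vg=v$, hence $vw^n=v$ and $\dim vW\le n$. For (W3), a nonzero element
of the kernel of $K[C]\to W$ is constant on cosets of
$\langle w^n\rangle$, so its support has at least $p\ge5$ elements.

A \emph{$C$-graph} is a finite metric graph $L$ with an isometric
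action of $C$ that is free on points. The distance between different
components is infinite. A \emph{system} $F$ on $L$ in a
finite-dimensional $W$-module $M$ is a family of $K$-subspaces
$F_z\subseteq M$, one for each point $z\in L$, with $F_{zg}=F_zg$. We
require that, for some invariant finite subdivision of $L$, the family
has a constant value $F_e$ on each open edge $e$, and that
$F_e\subseteq F_z$ for both ends $z$ of $e$. Summing over $C$-orbits
of vertices $z$ and of edges $e$, put
\begin{gather*}
 \chi(F)=\sum_z\dim F_z-\sum_e\dim F_e,\qquad
 \ell(F)=\sum_e\operatorname{length}(e)\dim F_e,\\
 \sigma(F)=\chi(F)+\ell(F)/\pi,\qquad s(F)=\sigma(F)-2|M|.
\end{gather*}
These numbers do not depend on the subdivision. A submodule $M_0$ of
$M$ gives a system $F\cap M_0$ in $M_0$ and an image system $F/M_0$ in
$M/M_0$. All four numbers are additive with respect to this pair.

For $v\in M$ let $\supp v=\{z:v\in F_z\}$. We call $F$ \emph{spurless}
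if, at every vertex, the space on each incident half-edge lies in the
sum of the spaces on the other incident half-edges. We call $F$
\emph{small} if $s(F\cap M_0)<0$ for every nonzero submodule $M_0$.
The graph $L$ is \emph{admissible} if every system $F$ on it satisfies
the following two conditions.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item If $F$ is spurless and its edge spaces span $M$, then
$s(F)\ge0$.
\item If $M=vW\ne0$, $s(F)<0$ and $x,y\in\supp v$, then
\[
 \sigma(F)\ge1+\dist(x,y)/\pi .
\]
\end{enumerate}
In the situation of (B) we have $\sigma(F)<2|M|\le2$, and therefore
$\dist(x,y)<\pi$.

\begin{lemma}\label{lem:small}
On any $C$-graph it suffices to check \textup{(B)} for small systems.
On an admissible graph every system has $\sigma\ge0$, and every
nonzero small system has $\sigma\ge1$.
\end{lemma}
\begin{proof}
Suppose that $s(F)<0$ but $s(F\cap M_0)\ge0$ for some $M_0\ne0$. Then
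$s(F/M_0)<0$ and $\sigma(F)\ge\sigma(F/M_0)$. So the first assertion
follows by induction on $\dim M$.

For the second, take a nonzero vector $v$ in some $F_x$. Condition (B)
with $x=y$ gives $\sigma(F\cap vW)\ge0$, and gives
$\sigma(F\cap vW)\ge1$ if $F$ is small. By induction,
$\sigma(F/vW)\ge0$.
\end{proof}

\begin{lemma}\label{lem:examples}
The following $C$-graphs are admissible:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for $C=1$, two points joined by any number of arcs of length
$\pi$;
\item for $|C|=pn$, a circle of length $pn\theta$ on which $w$ acts as
the rotation by $\theta$, provided that $n\theta\ge2\pi$;
\item an admissible graph $L$ with an orbit of isolated vertices
added;
\item for $C=1$, an admissible graph $L$ with a pendant edge added.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The interior of each arc contributes at least zero to $\sigma$. In
the situation of (A), both poles carry $M$, so $\sigma\ge2\dim M$. In
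(B) the system is just the subgraph $\supp v$. It cannot contain both
poles, so it is a forest. It is connected because $\sigma<2$, and (B)
follows.

(b) In (A) all edges carry $M$, so
$\sigma\ge\theta\dim M/\pi\ge2|M|$.

For (B), let $F$ be small. The submodule $\bigcap_zF_z$ is zero, by
the computation just made. Regard $F$ as a representation of a quiver
of type $\widetilde A$ on the circle $L/C$. By the classification of
such representations \cite{DF}, it is a direct sum of strings and
bands. There are no bands, since a band lies in $\bigcap_zF_z$. The
maps from edge spaces to vertex spaces are injective, so each string
begins and ends at a vertex and has $\chi=1$. As $\sigma<2$, there is
just one string. It is given by a vector $v_0$ on a closed segment $T$
of length $\ell(F)<\pi$ in the universal cover $\widetilde L$. Thus
$F_z$ is spanned by the vectors $v_0w^j$ with $\tilde z\in Tw^j$,
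where $\tilde z$ is a lift of $z$.

It follows that $v=v_0w^iP(w)=v_0w^jQ(w)$, where $\tilde x\in Tw^i$,
$\tilde y\in Tw^j$, and $P,Q$ are polynomials with nonzero constant
terms and degrees less than $\pi/\theta\le n/2$. Since
$2|M|>\sigma\ge1$, we have $\dim M>2n$. Also $v_0$ generates $M$.
Hence $(w-1)^{2n}$ divides $w^iP-w^jQ$ in the Laurent polynomial ring.

Reduce modulo $w^n-1$. Both $j-i$ and $i-j$ must have residues in
$[0,n/2)$, so $i\equiv j\pmod n$, and then $P=Q$. Therefore
$w^{j-i}-1$ is divisible by $(w-1)^{n+1}$, which means that
$pn\mid j-i$. So $x$ and $y$ lie on a single translate of $T$ in $L$,
and $\dist(x,y)\le\ell(F)$.

(c), (d) Condition (A) is immediate, since a spurless system vanishes
on a pendant edge. For (B), let $F'$ be a small system on the new
graph. Its restriction $F$ to $L$ is small too.

Suppose that $F'$ is nonzero on the new orbit in (c), or has a
component disjoint from $L$ in (d). Then
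$2>\sigma(F')\ge\sigma(F)+1$, so $F=0$ by Lemma~\ref{lem:small}. In
(c) it follows from (W2) that $\supp v$ is a point, and in (d) it is a
segment. So (B) holds. In the remaining cases $F'$ is $F$ with at most
one segment attached, and (B) for $F'$ follows from (B) for $F$.
\end{proof}

\subsection{Lengthening edges}
The system \emph{generated by $v$ on} a subgraph $T$ of a subdivision
of $L$ is defined by $F_z=\operatorname{span}\{vg:z\in Tg\}$. If
$vW\cong W$ and $T$ meets each orbit at most twice, then (W3) gives
\begin{equation}\label{eq:monomial}
 F_x\cap F_y=\operatorname{span}\{vg:x,y\in Tg\}.
\end{equation}

\begin{lemma}\label{lem:lengthen}
Admissibility is preserved when the lengths of edges are increased
equivariantly.
\end{lemma}
\begin{proof}
Lengthening does not decrease $\sigma$, so (A) is preserved. Let
$F,v,x,y$ satisfy the hypotheses of (B) for the new lengths. They then
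satisfy them for the old lengths, which we use until the last
paragraph. Let $P$ be a shortest path from $x$ to $y$, and let
$t<\pi$ be its length. We have $1+t/\pi\le\sigma(F)<2|M|\le2$.

Let $\widehat P$ be the family of subspaces of $K[C]$ generated by $1$
on $P$. The numbers $\chi$ and $\sigma$ make sense for it, and
$\sigma(\widehat P)=1+t/\pi$. We claim that every nonzero subsystem
$Q$ of $\widehat P$ has $\chi(Q)\ge1$, and that $\chi(Q)\ge2$ if
$Q\ne\widehat P$ and $1\in Q_x\cap Q_y$.

To see this, lift $P$ to the universal cover of its component of
$L/C$, and order the free group of deck transformations, as for the
stackings of \cite{LW}. This orders the cells of $P$ over each cell of
$L/C$, compatibly with incidence. These cells index the bases of the
spaces of $\widehat P$. The leading cells of the nonzero vectors of
$Q$ form a subcomplex of the interval $P$, with Euler characteristic
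$\chi(Q)$. The claim follows.

Define $\varphi\colon K[C]\to M$ by $g\mapsto vg$, and put
$Q=\widehat P\cap\varphi^{-1}(F)$. If $Q\ne\widehat P$, then
\[
 \sigma(F+\varphi\widehat P)=\sigma(F)+\sigma(\widehat P)-\sigma(Q)
 \le\sigma(F)-1+t/\pi .
\]
This is less than both $2|M|$ and $1+t/\pi$, contrary to (B). Hence
$\varphi\widehat P\subseteq F$. If $\varphi$ were not injective on
each space of $\widehat P$, the claim would give
$\sigma(\varphi\widehat P)\le t/\pi<1$, again contrary to (B).

Thus $P$ passes through the orbit of each edge $e$ at most $\dim F_e$
times. So lengthening increases $\ell(F)$ by at least as much as it
increases the length of $P$. This proves (B) for the new lengths.
\end{proof}

\subsection{Attaching arcs}
The next result lets us attach arcs slightly shorter than $\pi$.

\begin{proposition}\label{prop:arcs}
Let $L$ be admissible. Let $\{x_i,y_i\}$, $1\le i\le m$, be unordered
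pairs of vertices, no two of the pairs in the same $C$-orbit, with
$\dist(x_i,y_i)\ge\pi$. Let $L^+$ be obtained by strictly lengthening
every edge of $L$, equivariantly. Let $L'$ be obtained from $L^+$ by
joining $x_ig$ to $y_ig$ with a new arc of length $\pi-\varepsilon$,
for all $i$ and all $g\in C$. Then $L'$ is admissible for all
sufficiently small $\varepsilon>0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:lengthen}, $L^+$ is admissible. Choose $\delta>0$ so
that every edge has been lengthened by at least $\delta$. Call a
system on $L^+$ \emph{cellular} if it is constant on each open edge of
the given cell structure. A subscript $L$ means that a quantity is
computed with the old lengths. Put
$\mu_j(F)=\dim(F_{x_j}\cap F_{y_j})$. This function is subadditive:
$\mu_j(F)\le\mu_j(F\cap M_0)+\mu_j(F/M_0)$.

A \emph{pair system of type $i$} is a system in $M=vW\cong W$
generated by $v$ on $\{x_i,y_i\}$. It has $s=0$. By
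\eqref{eq:monomial}, it has $\mu_i=1$ and $\mu_j=0$ for $j\ne i$.

\smallskip\noindent
\emph{Step 1: a gap.} There is $\eta>0$ with the following property.
If $F$ is a cellular system on $L^+$ in $M=vW\ne0$ and
$v\in F_{x_i}\cap F_{y_i}$, then either $s(F)\ge\eta$ or $F$ is a pair
system of type $i$.

Since $\dim M\le d$, there are only finitely many possible values of
$s(F)$. So it suffices to treat the case $s(F)\le0$. By (B) we have
$s_L(F)\ge0$. Hence all edge spaces vanish, and $\sigma(F)=2|M|$ is
equal to $1$ or $2$. If it is $1$, then $x_i$ and $y_i$ lie in one
orbit and carry one-dimensional spaces, contrary to (W2). If it is
$2$, then $M\cong W$ and $F$ is a pair system.

\smallskip\noindent
\emph{Step 2: condition \textup{(A)}.} Let $F'$ be a spurless system
on $L'$ whose edge spaces span $M$. We may replace each vertex space
by the sum of the adjacent edge spaces. Then $F=F'|_{L^+}$ is
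cellular, and the $i$th arc carries a constant space
$U_i\subseteq F_{x_i}\cap F_{y_i}$. We have
\begin{equation}\label{eq:loss}
 s(F')=s(F)-\frac{\varepsilon}{\pi}\sum_i\dim U_i .
\end{equation}

Put $M_0=\sum_iU_iW$. Filter $M_0$ so that each factor is generated by
the image of a vector of some $U_i$. Each factor has $s_L\ge0$ by (B).
The quotient $F/M_0$ has $s_L\ge0$ by (A). Thus $s_L(F)\ge0$. Writing
$E=\sum_e\dim F_e$, the sum over the orbits of edges of $L$, we obtain
\begin{equation}\label{eq:E}
 s(F)\ge\delta E/\pi .
\end{equation}

Now fix $j$, and build a filtration of $M$ with nonzero cyclic factors
by adjoining generators in three stages. First adjoin at most $E$
vectors to generate the span of the edge spaces of $F$. Each resulting
factor has $s\ge-2$, by Lemma~\ref{lem:small}. Next adjoin vectors of
the $U_i$ with $i\ne j$, until we reach a submodule $M_1$ containing
all these spaces. Finally adjoin vectors of $U_j$.

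No factor of the last stage is a pair system. Indeed, at most one
other arc of type $j$ ends at $x_j$. Since $F'$ is spurless, the image
of $U_j$ in $M/M_1$ is either zero or invariant under some $g\ne1$. By
(W2), a factor of the last stage that is isomorphic to $W$ therefore
has $\mu_j\ge2$.

The pair systems of the second stage have $s=\mu_j=0$. Let $q$ be the
number of the other factors in the last two stages. Step 1 and
subadditivity give
\[
 s(F)\ge\eta q-2E,\qquad \dim U_j\le\mu_j(F)\le d(q+E).
\]
Together with \eqref{eq:E}, this yields $\dim U_j\le\kappa\,s(F)$,
where $\kappa$ depends only on $d$, $\eta$ and $\delta$. By
\eqref{eq:loss}, condition (A) holds as soon as
$\varepsilon m\kappa\le\pi$.

\smallskip\noindent
\emph{Step 3: condition \textup{(B)}.} Assume also that
\[
 \varepsilon<\delta,\qquad \varepsilon<\pi/(2d),\qquad
 \varepsilon md<\pi\eta .
\]
Let $F'$ be a small system on $L'$ in $M=vW$, and let
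$x,y\in\supp v$. Recall that $\sigma(F')<2$.

Over each closed edge of $L'$, the system $F'$ is a direct sum of
\emph{bars}, that is, constant one-dimensional systems on closed
subintervals. This is the decomposition of a representation of a
quiver of type $A$. We call a bar \emph{full}, a \emph{hair}, or
\emph{inner} according as it contains two, one, or no ends of the
edge. Bars reduced to an end are ignored.

Let $F=F'|_{L^+}$, and let $F^\flat\subseteq F$ be the cellular system
formed by the vertex spaces and the full bars. Counting over orbits,
let $u\le md$ be the number of full bars on new arcs. Then
\begin{equation}\label{eq:bars}
 \sigma(F')=\sigma(F^\flat)-\frac{\varepsilon u}{\pi}
 +\sum_{\text{hairs}}\frac{\text{length}}{\pi}
 +\sum_{\text{inner bars}}\Bigl(1+\frac{\text{length}}{\pi}\Bigr).
\end{equation}

Suppose first that $u>0$, and let $v_0$ span a full bar on a new arc
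$T$. Apply \eqref{eq:bars} to $F'\cap v_0W$. Since $F'$ is small, we
get $s(F^\flat\cap v_0W)<\eta$. By Step 1, $F^\flat\cap v_0W$ is a
pair system. Hence $M=v_0W\cong W$ and $u=1$.

Now \eqref{eq:bars} shows that there are no inner bars and that the
hairs have total length less than $\varepsilon$. In particular, hairs
from opposite ends of an edge do not meet. So $\chi(F')=1$, and all
spaces $F'_z$ have dimension at most two. Let $F^0$ be the system
generated by $v_0$ on $T$. Every point of $\supp v$ is joined within
$\supp v$ to a point $z$ with $v\in F^0_z$. Two translates of $T$ have
at most one common point. So, by \eqref{eq:monomial}, any two distinct
such points $z$ lie on a translate of $T$ contained in $\supp v$.

Thus $\supp v$ is connected. By (W3), it meets the orbit of any point
$z$ at most $\dim F'_z$ times. Hence $\dist(x,y)\le\ell(F')$, as
required.

Suppose now that $u=0$. Then $F$ is small on $L^+$, and $F^\flat$ is
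small on $L$. There are three cases.

\emph{Case 1: some new arc carries an inner bar.} Then $\sigma(F)<1$,
so $F=0$ by Lemma~\ref{lem:small}. Hence $F'$ consists of the
translates of this one bar, and $|M|>1/2$. By (W2), $\supp v$ is a
single translate of the bar, and (B) holds.

\emph{Case 2: hairs from opposite ends of some new arc meet.} These
two hairs contribute at least $1-\varepsilon/\pi$ to \eqref{eq:bars}.
Since $F^\flat\ne0$, Lemma~\ref{lem:small} gives
\[
 1\le\sigma_L(F^\flat)\le\sigma(F^\flat)<1+\varepsilon/\pi .
\]
As $\varepsilon<\delta$, the edge spaces of $F^\flat$ vanish. So
$F^\flat$ is generated by one vector $v_0$ at one vertex. There are no
inner bars. Also $2|M|>2-\varepsilon/\pi$, which forces $M\cong W$.

Therefore $\chi(F')=1$, and $F'$ is generated by $v_0$ on a union $T$
of hairs issuing from that vertex. The set $T$ is connected, has
length at most $\ell(F')$, and meets each orbit at most twice. By
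\eqref{eq:monomial}, $x$ and $y$ lie on a common translate of $T$, and
(B) holds.

\emph{Case 3: neither of these occurs.} If $x$ is interior to a new
arc, then all bars through $x$ are hairs from the same end $x_0$, and
$[x,x_0]\subseteq\supp v$. Otherwise put $x_0=x$. Define $y_0$
likewise. By (B) for $L^+$,
\[
 \sigma(F)\ge1+\dist(x_0,y_0)/\pi .
\]
In particular $|M|>1/2$. The set $P=[x,x_0]\cup[y,y_0]$ meets each
orbit at most twice. Where it does so twice, the space $F'_z$ has
dimension at least two, by (W2). Hence
$\sigma(F')\ge\sigma(F)+\operatorname{length}(P)/\pi$, and (B)
follows.
\end{proof}

\section{From admissible complexes to fixed-point-free modules}
\label{sec:modules}
\subsection{Complexes and partial modules}
A \emph{complex} $X$ consists of the following data.
\begin{itemize}
\item A finite connected graph with positive edge lengths. Loops and
multiple edges are allowed. The reverse of an oriented edge $e$ is
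$\bar e$.
\item A finite cyclic $p$-group $C_v$, possibly trivial, at each
vertex $v$. We write $\widetilde W_v$ and $W_v$ for the associated
rings.
\item A finite set of \emph{triangles}. A triangle is a closed path
$e_1c_1e_2c_2e_3c_3$, where $c_i$ lies in the group at the terminal
vertex of $e_i$, and where the three lengths satisfy the strict
triangle inequalities.
\end{itemize}
We realize each triangle in the hyperbolic plane, so its angle sum is
less than $\pi$. Let $G(X)$ be the fundamental group of this graph of
groups, with trivial edge groups, modulo the triangles.

The \emph{link} $L_v$ is the $C_v$-graph whose vertices are the pairs
$(e,g)$, where $e$ starts at $v$ and $g\in C_v$. Each corner
$(e,c,e')$ of a triangle at $v$ contributes, for each $g$, an edge
from $(\bar e,cg)$ to $(e',g)$. Its length is the angle of the corner.
We call $X$ \emph{admissible} if all its links are admissible.

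Fix an admissible complex $X$. We shall prove the following.

\begin{proposition}\label{prop:module}
The group $G(X)$ acts on a nonzero torsion-free abelian group in such
a way that $1+g+\dots+g^{p-1}=0$ for every element $g$ of order $p$ of
every $C_v$. In particular, the groups $C_v$ embed in $G(X)$.
\end{proposition}

A \emph{partial module} $N$ assigns a finite-dimensional $W_v$-module
$N_v$ to each vertex $v$. To each oriented edge $e$ starting at $v$ it
assigns a subspace $N_e\subseteq N_v$ and a linear isomorphism
$\tau_e\colon N_e\to N_{\bar e}$, with $\tau_{\bar e}=\tau_e^{-1}$.
Paths in $X$ thus act by partially defined linear maps, which we call
\emph{transport}.

For a triangle $f$, let $N_f$ be the space of vectors at its initial
vertex that can be transported around $f$ and return to themselves.
Choose an orientation of each edge, and let sums over edges run over
these. Put
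\[
 \chi(N)=\sum_v|N_v|-\sum_e\dim N_e+\sum_f\dim N_f .
\]
Let $H_0(N)$ be the quotient of $\bigoplus_v(N_v)_{C_v}$ by the
relations $y\tau_e=y$, and put $b(N)=\dim H_0(N)$.

Consider a family $S$ of subspaces $S_f\subseteq N_f$. By transport,
each side $t$ of a triangle lying on an edge $e$ receives a subspace
$S_t\subseteq N_e$. We call $S$ \emph{spurless} if each $S_t$ is
contained in the sum of the $S_{t'}$ over the other sides $t'$ lying
on the same edge.

\subsection{A Gauss--Bonnet inequality}
\begin{lemma}\label{lem:GB}
Every partial module satisfies $\chi(N)\le b(N)$. If equality holds,
then each $N_v$ is free over $W_v$, and $N$ has no nonzero spurless
family.
\end{lemma}
\begin{proof}
A sum of spurless families is spurless, so there is a largest one, say
$S$. Let $S_e$ be the sum of the spaces $S_t$ on $e$, and put
$S_{\bar e}=S_e\tau_e$. Let $S_v$ be the submodule generated by the
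$S_e$ with $e$ starting at $v$. Put
\[
 \chi(S)=\sum_v|S_v|-\sum_e\dim S_e+\sum_f\dim S_f .
\]

Assign $S_eg$ to the vertex $(e,g)$ of $L_v$. To each edge of $L_v$
coming from a corner of $f$, assign the corresponding translate of the
transport of $S_f$. This is a spurless system on $L_v$ whose edge
spaces span $S_v$. Apply (A) and sum over $v$. If $\alpha_f<\pi$ is
the angle sum of $f$, we get
\[
 2\sum_e\dim S_e-\sum_f\Bigl(3-\frac{\alpha_f}{\pi}\Bigr)\dim S_f
 \ \ge\ 2\sum_v|S_v| .
\]
Hence $\chi(S)\le0$, with equality only if $S=0$.

Next consider the chain complex
\[
 \bigoplus_fN_f/S_f\longrightarrow\bigoplus_eN_e/S_e
 \longrightarrow\bigoplus_v(N_v/S_v)_{C_v}.
\]
The first map sends a vector to the signed sum of its transports to
the three sides. The second is $y\mapsto y\tau_e-y$, and its cokernel
is a quotient of $H_0(N)$.

The first map is injective. Indeed, if $(y_f)$ lies in its kernel,
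then the family $(S_f+Ky_f)$ is spurless, and so $y_f\in S_f$. Taking
Euler characteristics and using (W1), we get
$\chi(N)-\chi(S)\le b(N)$. Thus $\chi(N)\le b(N)$. Equality forces
$S=0$, and then it forces equality in (W1) for every $N_v$.
\end{proof}

\subsection{Folding in characteristic \texorpdfstring{$p$}{p}}
\begin{lemma}\label{lem:fold}
There are nonzero free $W_v$-modules $V_v$, possibly of infinite rank,
and linear isomorphisms $\tau_e\colon V_v\to V_{v'}$ for the edges $e$
from $v$ to $v'$, with $\tau_{\bar e}=\tau_e^{-1}$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item transport around each triangle is the identity;
\item $V$ has no nonzero finite-dimensional spurless family.
\end{enumerate}
\end{lemma}
\begin{proof}
We describe two moves $N\to N'$ on partial modules. Each induces an
isomorphism on $H_0$ and does not decrease $\chi$.

\emph{Expansion.} Let $e$ run from $v$ to $v'$, and let
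$y\in N_v\setminus N_e$. Add a free summand of rank one to $N_{v'}$,
and extend $\tau_e$ by sending $y$ to its generator. Both assertions
are clear for this move.

\emph{Folding.} Suppose that $y\in N_v$ can be transported around a
triangle $f$ and returns as $y+z$. Let $Z$ be the smallest family of
submodules of the vertex modules that contains $z$ and is closed under
all the partial maps $\tau_e$. Then $Z$ and $N'=N/Z$ are partial
modules, and $Z_{f'}=Z\cap N_{f'}$ for every triangle $f'$. The space
$H_0(Z)$ is spanned by the class of $z$, and $z$ vanishes in $H_0(N)$.
So $H_0(N')=H_0(N)$.

The space $N_{f'}/Z_{f'}$ embeds in $N'_{f'}$ for every $f'$, and the
image of $y$ lies in $N'_f$. If $y\notin N_f+Z_v$, it follows from
Lemma~\ref{lem:GB} that
\[
 \chi(N')\ge\chi(N)-\chi(Z)+1\ge\chi(N)-b(Z)+1\ge\chi(N).
\]
Otherwise write $y=y_0+z_0$, with $y_0\in N_f$ and $z_0\in Z_v$. Then
$z_0$ can be transported around $f$ within $Z$, and it returns as
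$z_0+z$. So $z$ vanishes in $H_0(Z)$, and $b(Z)=0$. In this case
Lemma~\ref{lem:GB} gives $\chi(N')\ge\chi(N)-\chi(Z)\ge\chi(N)$.

Start from the partial module that is $W_v$ at one vertex and zero
elsewhere, with all $N_e=0$. It has $\chi=b=1$. By Lemma~\ref{lem:GB},
every partial module obtained from it by moves has $\chi=b=1$, has
free vertex modules, and has no nonzero spurless family.

All these modules are finite sets. We can therefore arrange a sequence
of moves in which every vector that appears is eventually
transportable along each edge at its vertex, and eventually returns to
itself around each triangle. Let $V$ be the direct limit. Then the
$\tau_e$ are bijective and (i) holds. Since $H_0(V)=K$, the modules
$V_v$ are nonzero. They are flat, hence free, because $W_v$ is local
and Artinian.

Finally, a finite-dimensional spurless family is described by finitely
many vectors and linear relations. So it lifts to some term of the
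sequence. This proves (ii).
\end{proof}

\subsection{Lifting to characteristic zero}
\begin{proof}[Proof of Proposition~\ref{prop:module}]
Take $V$ from Lemma~\ref{lem:fold}. Let $Y_v=V_v^*$, with the
contragredient actions and transport. The module $W_v$ is self-dual.
So $Y_v$ is a product of copies of $W_v$, and is therefore flat and
free. Let $U_v$ be the $p$-adic completion of a free
$\widetilde W_v$-module with $U_v/pU_v=Y_v$.

Each $U_v$ is the completion of a free $\Z_p$-module. Hence linear
maps between the $Y_v$ lift to $\Z_p$-linear maps between the $U_v$,
and lifts of isomorphisms are isomorphisms. Choose a lift $T_e$ of the
transport along each edge in its chosen orientation, and put
$T_{\bar e}=T_e^{-1}$.

Suppose that transport around each triangle is congruent to $1$ modulo
$p^k$. This holds for $k=1$. Write $v(e)$ and $v(f)$ for initial
vertices. Replacing $T_e$ by $(1+p^kB_e)T_e$ changes the transport
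around $f$, modulo $p^{k+1}$, by $p^k(DB)_f$. Here
\[
 D\colon\bigoplus_e\End_K(Y_{v(e)})\longrightarrow
 \bigoplus_f\End_K(Y_{v(f)})
\]
takes the signed sum, over the three sides of $f$, of the reductions
of the $B_e$, conjugated back to $v(f)$ by transport. Under the
identification $\End_K(Y_v)=(V_v\otimes Y_v)^*$, the map $D$ is the
transpose of
\[
 \partial\colon\bigoplus_fV_{v(f)}\otimes Y_{v(f)}\longrightarrow
 \bigoplus_eV_{v(e)}\otimes Y_{v(e)},
\]
which sends a tensor to the signed sum of its transports to the three
sides.

Let $\partial(\Lambda_f)=0$, and let $S_f$ be the smallest subspace
with $\Lambda_f\in S_f\otimes Y_{v(f)}$. On each edge, the tensor
coming from one side is a signed sum of the tensors coming from the
other sides. So $(S_f)$ is a finite-dimensional spurless family, and
it vanishes by Lemma~\ref{lem:fold}. Thus $\partial$ is injective and
$D$ is surjective.

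We can therefore correct the $T_e$ so that transport around each
triangle is congruent to $1$ modulo $p^{k+1}$. The successive
corrections converge $p$-adically. In the limit $G(X)$ acts on $U_v$,
for any base vertex $v$. The required relations hold because each
$U_v$ is a $\widetilde W_v$-module.
\end{proof}

\section{Construction of the groups}\label{sec:groups}
\subsection{Taut paths}
Two operations on a complex preserve both its group and its
admissibility.

The first is \emph{subdivision} into smaller hyperbolic triangles,
with trivial groups at the new vertices. The old links are unchanged
as metric graphs, and the new links are those of
Lemma~\ref{lem:examples}(a).

The second is \emph{shrinking}, that is, multiplying all edge lengths
by a common factor less than one. By comparison of triangles in planes
of different curvature, this strictly increases all angles. So
Lemma~\ref{lem:lengthen} applies.

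An \emph{extension} of $X$ is an admissible complex $X'$ obtained by
these operations and by adding vertices, edges and triangles. It comes
with a homomorphism $G(X)\to G(X')$ that respects the vertex groups.

Let $\gamma=e_1c_1\cdots e_rc_r$ be a closed path, with indices taken
modulo $r$. Its $i$th \emph{turn} is the orbit of the unordered pair
$\{(\bar e_i,c_i),(e_{i+1},1)\}$ in the link of the terminal vertex of
$e_i$. We call $\gamma$ \emph{taut} if the two points of each such
pair are at distance at least $\pi$.

\begin{lemma}\label{lem:taut}
Let $X$ be admissible, and suppose that $g\in G(X)$ is not conjugate
into a vertex group. Then, in some subdivision of $X$, the conjugacy
class of $g$ is represented by a taut path.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:module}, the vertex groups embed in $G(X)$.
So $X$ develops to a connected piecewise hyperbolic complex
$\widetilde X$ with links $L_v$. The group $G(X)$ acts on
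$\widetilde X$ properly and cocompactly by isometries, and freely away
from the vertices.

The displacement of $g$ attains its minimum at some point $x$
\cite[II.6.10]{BH}, and this minimum is positive. By minimality, the
$\langle g\rangle$-translates of a geodesic from $x$ to $gx$ form a
local geodesic. A geodesic segment consists of finitely many straight
pieces, and at each point of a local geodesic the incoming and
outgoing directions are at distance at least $\pi$ in the link
\cite[Chapters I.5 and I.7]{BH}. Subdivide $X$ so that the image of
this local geodesic is an edge path.
\end{proof}

The next lemma removes the self-overlaps of a path. Its role is like
that of the folding of pieces in Brown's metrics on small cancellation
complexes \cite{Brown}.

\begin{lemma}[Cutting corners]\label{lem:corners}
Let $X$ be admissible, and let $\gamma$ be a taut path that is not a
proper power of a closed path. In some extension of $X$, the conjugacy
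class of $\gamma$ is represented by a taut path that uses no
unoriented edge twice.
\end{lemma}
\begin{proof}
Subdivide $X$ so that the edges of $\gamma$ are bisected, and shrink.
For each distinct turn of the original path, attach one triangle. Two
of its sides are the half-edges adjacent to the turn, the angle
between them is $\pi-\varepsilon$, and its third side is a new edge,
which we call a \emph{chord}. The group does not change.

At the original vertices of $\gamma$ the links acquire arcs as in
Proposition~\ref{prop:arcs}. At the midpoints they acquire pendant
edges. So the new complex is admissible for small $\varepsilon$.

Replace $\gamma$ by the path along the chords, which again has $r$
edges. A turn of the new path joins the tips of two pendant edges.
These are attached at the two opposite directions of a bisected edge,
which are at distance at least $\pi$. So the new path is taut.

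A triple $(e,c,e')$ has the same turn as its reverse
$(\bar e',c^{-1},\bar e)$, and as no other triple. In a taut path no
triple equals its reverse. Indeed, equality would give $e'=\bar e$ and
$c^2=1$, hence $c=1$. So the $i$th oriented chord determines the
triple $(e_i,c_i,e_{i+1})$, and reversing the chord reverses the
triple.

Perform this operation $r$ times. The $i$th oriented edge of the
resulting path determines the subpath $e_ic_i\cdots e_{i+r}$ of
$\gamma$. If two of these oriented edges were equal, $\gamma$ would be
a proper power. If one were the reverse of another, the periodic
sequence $\cdots e_ic_ie_{i+1}\cdots$ would be invariant under a
reflection. The centre of this reflection would be an edge or a triple
equal to its own reverse, which is impossible.
\end{proof}

\subsection{Imposing relations}
\begin{proposition}\label{prop:torsion}
Let $X$ be admissible and $g\in G(X)$. In some extension of $X$, the
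image of $g$ is conjugate into a vertex group.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:taut} and~\ref{lem:corners}, we may assume that $g$
is conjugate to a power of a taut path $\gamma=e_1c_1\cdots e_rc_r$
that uses no unoriented edge twice. In particular, its turns are
distinct.

Shrink by the factor $1/2$. Choose $\varepsilon$ so that
Proposition~\ref{prop:arcs} applies to these turns at every vertex.
Now shrink further, until the isosceles hyperbolic triangles with
bases $e_i$ and legs of length one have all their base angles at least
$(\pi-\varepsilon)/2$. This is possible because the base angles tend
to $\pi/2$ as the base tends to zero.

Let $\theta>0$ be the sum of the $r$ apex angles. Choose a power $n$
of $p$ with $n\theta\ge2\pi$. Add a vertex $o$ whose group
$\langle w\rangle$ has order $pn$. Add edges $\rho_i$ of length one
from $o$ to the initial vertices of the $e_i$, and add the triangles
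\[
 \rho_ie_ic_i\bar\rho_{i+1}\quad(1\le i<r),\qquad
 \rho_re_rc_r\bar\rho_1w^{-1}.
\]
Then $\rho_1\gamma\bar\rho_1=w$ in the new group.

The link of $o$ is the circle of Lemma~\ref{lem:examples}(b). In the
old links, each turn of $\gamma$ acquires an orbit of arcs of length
at least $\pi-\varepsilon$. These links are admissible by
Proposition~\ref{prop:arcs} and Lemma~\ref{lem:lengthen}.
\end{proof}

\begin{proposition}\label{prop:conj}
Let $X$ be admissible, and let $c\in C_v$ and $h\in C_{v'}$ be
nonidentity elements. In the group of some extension of $X$, the
element $h$ is a product of three conjugates of $c$.
\end{proposition}
\begin{proof}
Shrink $X$. Add a vertex $o$ with trivial group, an edge $t_0$ from
$o$ to $v'$, and edges $t_1,t_2,t_3$ from $o$ to $v$. Attach an
octagon along
\[
 (t_0h^{-1}\bar t_0)(t_1c\bar t_1)(t_2c\bar t_2)(t_3c\bar t_3).
\]
We make the octagon from eight hyperbolic triangles around a new
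central vertex with trivial group. Each has angle $\pi/4$ at the
centre, angle $\pi/4$ at $o$, and angle $(\pi-\varepsilon)/2$ at $v$
or $v'$. The links of the centre and of $o$ are then circles of length
$2\pi$, which are admissible by Lemma~\ref{lem:examples}(a).

At $v$ and $v'$ we first add the orbits of the vertices
$(\bar t_i,1)$, using Lemma~\ref{lem:examples}(c). The octagon then
adds arcs of length $\pi-\varepsilon$ between pairs of these isolated
vertices, and the four pairs lie in distinct orbits. So
Proposition~\ref{prop:arcs} applies for small $\varepsilon$.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $X_0$ be a single vertex carrying a group of order $p$. Its link
is empty, so $X_0$ is admissible. The group of any complex is
countable. Hence we can choose successive extensions $X_1,X_2,\ldots$
so that, for every $k$:
\begin{itemize}
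\item Proposition~\ref{prop:torsion} is eventually applied to the
image of each element of $G(X_k)$;
\item Proposition~\ref{prop:conj} is eventually applied to each pair
of nonidentity elements of vertex groups of $X_k$.
\end{itemize}
Let $G=\varinjlim G(X_k)$. Every element of $G$ is conjugate into a
vertex group, so $G$ is a $p$-group.

Let $A_k$ be the $G(X_k)$-module given by
Proposition~\ref{prop:module}, and put
\[
 A=\prod_kA_k\Big/\bigoplus_kA_k .
\]
This is a nonzero torsion-free abelian group. An element of $G(X_j)$
acts on $A_k$ for all $k\ge j$, so $G$ acts on $A$.

Let $g$ be an element of order $p$ of a vertex group. It satisfies
$1+g+\dots+g^{p-1}=0$ on $A$. Thus $ag=a$ implies $pa=0$, and hence
$a=0$. So the vertex groups embed in $G$, and $G\ne1$. Every
nonidentity element of $G$ has a power conjugate to such an element
$g$. Therefore $G$ acts freely on $A$.

By construction, for any nonidentity $c,h\in G$, the element $h$ is a
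product of three conjugates of $c$. Hence $G$ is simple. It is not
abelian, since otherwise $c=c^3$ for all $c$. A nonabelian simple
$p$-group is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $G$ be as in Theorem~\ref{thm:simple}. Its finite subgroups are
cyclic, by Burnside's theorem. Choose $a\in G$ of order $p$, and a
conjugate $b$ of $a$ with $\langle a\rangle\ne\langle b\rangle$. The
group $H=\langle a,b\rangle$ acts freely. It is not cyclic, so it is
infinite.

If $H$ had a central element $z$ of order $p$, then
$\langle z,a\rangle$ and $\langle z,b\rangle$ would be finite, hence
cyclic. This would give
$\langle a\rangle=\langle z\rangle=\langle b\rangle$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
A normal subgroup of order $p$ in a $p$-group is central, so (i)
implies (ii). By Theorem~\ref{thm:simple}, (ii) implies (iii).

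Assume (iii). A fixed-point-free involution $t$ fixes each $a+at$, so
$t=-1$. This gives (i) for $p=2$. For $p=3$ we use Zhurtov's theorem
\cite{Zhurtov}: a periodic group of regular automorphisms of an
abelian group that is generated by elements of order three is finite.
In a $3$-group acting freely, the elements of order three therefore
generate a finite subgroup. This subgroup is cyclic by Burnside's
theorem, which gives (i).
\end{proof}

\section{External inputs and scope}
The proof of Theorem~\ref{thm:simple} uses only standard external
results. These are the classification of representations of quivers of
types $A$ and $\widetilde A$, the orderability of free groups, the
freeness of flat modules over local Artinian rings, and the basic
geometry of piecewise hyperbolic complexes in \cite{BH}. Zhurtov's
theorem enters only in the case $p=3$ of Theorem~\ref{thm:range}. No
computer calculation is involved. The hypothesis $p\ge5$ is used in
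(W2), (W3) and Lemma~\ref{lem:examples}(b). We do not claim that the
simple group is finitely generated, or that it acts freely on a
periodic abelian group.

\begin{remark}[Why the modules are infinite-dimensional]
Take $a,b$ as in the proof of Theorem~\ref{thm:two}. Each of the
elements $a,b,ab,\ldots,a^{p-1}b$ is annihilated by a cyclotomic
polynomial $\Phi_{p^k}$ with $k\ge1$. These finitely many relations
already have no solution in complex matrices. Indeed, $\Phi_p(a)=0$
would give $\sum_j\tr(a^jb)=0$. But the average of the Galois
conjugates of a primitive $p^k$th root of unity is negative for $k=1$
and zero for $k>1$, and $b$ has $k=1$. So the later stages of the
construction have no finite-dimensional models in characteristic zero.
\end{remark}

\section*{AI assistance disclosure}
This manuscript, including its proofs, was produced by an AI language
model.

\end{document}
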